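\documentclass[11pt]{amsart}
\usepackage{amssymb,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{theorem}

\def\coker{\operatorname{coker}}
\def\Cdot{\check C^\bullet}
\def\bsf{{\boldsymbol{f}}}
\def\bsh{{\boldsymbol{h}}}
\def\bsx{{\boldsymbol{x}}}
\def\bsy{{\boldsymbol{y}}}
\def\bsX{{\boldsymbol{X}}}
\def\fraka{\mathfrak{a}}
\def\frakp{\mathfrak{p}}
\def\FF{\mathbb{F}}
\def\KK{\mathbb{K}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\ge{\geqslant}
\def\le{\leqslant}
\def\to{\longrightarrow}

\begin{document}
\title[Bockstein homomorphisms over regular rings]{Bockstein homomorphisms and integer torsion in the local cohomology of regular rings}
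\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\fraka$ be an ideal of an arbitrary regular ring $R$. We show that only finitely many prime integers are zerodivisors on the modules $H^k_\fraka(R)$. We also show that the Koszul cohomology criterion of Singh and Walther for the vanishing of Bockstein homomorphisms holds over every regular ring, ramified or not. For polynomial rings over $\ZZ$, the primes with a nonzero Bockstein homomorphism are bounded in terms of the number and degrees of the generators of $\fraka$ alone.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $R$ be a commutative Noetherian ring, let $\fraka$ be the ideal generated by $\bsf=f_1,\dots,f_t$, and let $p$ be a prime integer that is a nonzerodivisor on $R$. The obstruction to lifting a local cohomology class from $R/pR$ to $R/p^2R$ is its image under the \emph{Bockstein homomorphism}
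\[
\beta^k_p\colon H^k_\fraka(R/pR)\to H^{k+1}_\fraka(R/pR)\,.
\]
For polynomial rings over $\ZZ$, Singh and Walther \cite[Theorem~3.1]{SW} proved that $\beta^k_p=0$ whenever $p$ is a nonzerodivisor on the Koszul cohomology module $H^{k+1}(\bsf;R)$, and hence for almost all $p$. Theorem~\ref{thm:main} establishes this criterion for \emph{every} regular ring. It also shows that, for every regular ring, almost all prime integers are nonzerodivisors on the modules $H^k_\fraka(R)$ themselves. No assumption is made on ramification, excellence, or dimension.

These questions originate in Lyubeznik's conjecture \cite[Remark~3.7]{Ly1} that $H^k_\fraka(R)$ has finitely many associated primes when $R$ is regular. The conjecture is true in positive characteristic \cite{HS}, and for regular local rings that contain $\QQ$ or are unramified \cite{Ly1,Ly3}. Bhatt, Blickle, Lyubeznik, Singh, and Zhang \cite{BBLSZ} proved it for smooth $\ZZ$-algebras, by showing that a prime integer that is a nonzerodivisor on Koszul cohomology is a nonzerodivisor on local cohomology; they also treat smooth algebras and power series rings over a discrete valuation ring. Murayama \cite{Mu} proved it for excellent regular rings of finite dimension for which each $R/pR$ is regular and $F$-finite.

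In the ramified case the conjecture is false, as Ma \cite{Ma} showed recently. Bhattacharyya \cite{Bh} obtained vanishing of Bockstein homomorphisms for certain ideals in ramified regular local rings, by transfer from an unramified ring. In general the methods of \cite{SW} and \cite{BBLSZ} do not apply: the first needs a flat lift of the Frobenius map, and the second needs $D$-module theory on a regular special fiber. Theorem~\ref{thm:main} shows that the prediction of Lyubeznik's conjecture about integer torsion is nonetheless correct in full generality. Combined with \cite{Mu}, it implies that the conjecture holds for each ideal of an excellent regular ring of finite dimension once a suitable integer is inverted, Corollary~\ref{cor:ass}.

Singh \cite{Si} produced $p$-torsion for every $p$ in the local cohomology of a hypersurface. As explained in \cite[Example~4.2]{SW}, it arises from a class $\eta$ that lifts modulo $p^2$ while its Frobenius image $F(\eta)$ does not. We start from the observation that, when $R$ is regular and Koszul cohomology has no $p$-torsion, the Frobenius images of integral Koszul classes generate $H^k_\fraka(R/pR)$, however singular $R/pR$ may be. This follows from a theorem of Peskine and Szpiro~\cite{PS}. To lift these generators we use two tools: a comparison with Serre's Witt vector Bockstein operations \cite{Se}, and a reduction to \cite{BBLSZ} by N\'eron--Popescu desingularization, which is also an ingredient of \cite{Mu}.

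Section~\ref{sec:frobenius} contains the results on the Frobenius action, and Section~\ref{sec:main} the main theorem. Section~\ref{sec:examples} has examples, and a question that we leave open. In Section~\ref{sec:poly} we return to $\ZZ[x_1,\dots,x_n]$. There we prove that $\beta^k_p=0$ once $p$ exceeds a bound that depends neither on $n$ nor on the coefficients of $\bsf$, Theorem~\ref{thm:uniform}, and we give an explicit bound for the torsion primes, Theorem~\ref{thm:effective}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Frobenius action}
\label{sec:frobenius}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Throughout this section $R$ is a Noetherian ring, $\fraka=(f_1,\dots,f_t)$, and $p$ is a prime integer that is a nonzerodivisor on $R$.

\begin{notation}
Elements of the Koszul complex $K^k(\bsf;R)$ are tuples $a=(a_I)$ indexed by the $k$-element subsets of $\{1,\dots,t\}$. The differential
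\[
\partial^k\colon K^k(\bsf;R)\to K^{k+1}(\bsf;R)
\]
is a matrix with entries $0$ and $\pm f_i$. Set $f_I=\prod_{i\in I}f_i$ and $\bsf^q=f_1^q,\dots,f_t^q$. The \v Cech complex $\Cdot(\bsf;R)$ is the direct limit of the complexes $K^\bullet(\bsf^q;R)$, where $(a_I)$ corresponds to $(a_I/f_I^q)$.

Taking $p$-th powers in each component is an additive endomorphism of the complex $\Cdot(\bsf;R/pR)$. It induces the Frobenius action $F$ on $H^k_\fraka(R/pR)$, which satisfies $F(r\eta)=r^pF(\eta)$. If $\eta$ is the class of a cocycle $a\in K^k(\bsf;R/pR)$ and $q=p^e$, then $F^e(\eta)$ is the class of the cocycle $a^{[q]}=(a_I^q)$ in $K^k(\bsf^q;R/pR)$.
\end{notation}

We use the following theorem of Peskine and Szpiro \cite[Th\'eor\`eme~I.1.7]{PS}. Let $N$ be a finitely generated module of finite projective dimension over a Noetherian ring of characteristic $p$. Then a free resolution of $N$ remains acyclic when the entries of its matrices are raised to the power $p^e$. As acyclicity is a local property, it suffices that $N$ have finite projective dimension at each prime ideal.

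\begin{lemma}
\label{lemma:generation}
Suppose that $p$ is a nonzerodivisor on $H^{k+1}(\bsf;R)$, and that $M=\coker\partial^k$ has finite projective dimension at each prime ideal containing $\fraka+pR$. Let $z_1,\dots,z_s$ generate $\ker\partial^k$, and let $\eta_1,\dots,\eta_s$ be their classes in $H^k_\fraka(R/pR)$. Then each $\eta\in H^k_\fraka(R/pR)$ satisfies
\begin{equation}
\label{eqn:generation}
\eta\ \in\ RF^e(\eta_1)+\dots+RF^e(\eta_s)\qquad\text{for all }e\gg0\,.
\end{equation}
\end{lemma}

\begin{proof}
The exact sequence $0\to H^{k+1}(\bsf;R)\to M\to K^{k+2}(\bsf;R)$ shows that $p$ is a nonzerodivisor on $M$. Extend
\[
\CD
R^s@>{(z_1,\dots,z_s)}>>K^k(\bsf;R)@>{\partial^k}>>K^{k+1}(\bsf;R)
\endCD
\]
to a free resolution of $M$. Since $p$ is a nonzerodivisor on $R$ and on $M$, free resolutions of $M$ and of its localizations stay acyclic modulo $p$. Thus we obtain a free resolution of $M/pM$ over $R/pR$, and $M/pM$ has finite projective dimension at each prime of $R/pR$ that contains $\fraka$. At the other primes the Koszul complex is split exact, so $M/pM$ is free there.

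By the theorem of Peskine and Szpiro, the sequence
\[
\CD
(R/pR)^s@>{(z_1^{[q]},\dots,z_s^{[q]})}>>K^k(\bsf^q;R/pR)@>>>K^{k+1}(\bsf^q;R/pR)
\endCD
\]
is exact for each $q=p^e$. For all large $q$, the class $\eta$ is represented by a cocycle in the middle term, and this cocycle is a linear combination of the $z_i^{[q]}$.
\end{proof}

The next lemma describes the obstruction to lifting modulo higher powers of $p$. For $m=1$, the map $\gamma_m$ below is $\beta^k_p$.

\begin{lemma}
\label{lemma:higher}
Set $H_j=H^k_\fraka(R/p^jR)$. Suppose $m\ge1$ is such that the reduction map $H_m\to H_1$ is surjective. Then:
\begin{enumerate}
\item The map $H_m\to H_j$ is surjective for each $j\le m$.
\item The connecting homomorphism $\delta\colon H_m\to H^{k+1}_\fraka(R/pR)$ of
\[
\CD
0@>>>R/pR@>{p^m}>>R/p^{m+1}R@>>>R/p^mR@>>>0
\endCD
\]
factors through an $R$-linear map $\gamma_m\colon H_1\to H^{k+1}_\fraka(R/pR)$. The kernel of $\gamma_m$ is the image of $H_{m+1}\to H_1$.
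\end{enumerate}
\end{lemma}

\begin{proof}
For $j\ge1$, multiplication by $p$ from $R/p^{j-1}R$ to $R/p^jR$ gives an exact sequence
\[
\CD
H_{j-1}@>\iota>>H_j@>>>H_1\,,
\endCD
\]
and the composition of the reduction $H_j\to H_{j-1}$ with $\iota$ is multiplication by $p$. Suppose $j\le m$ and $H_m\to H_{j-1}$ is surjective. Then the image of $H_m$ in $H_j$ contains $\iota(H_{j-1})$ and maps onto $H_1$, so it equals $H_j$. This proves (1) by induction.

It follows that the kernel of $H_m\to H_1$ is $\iota(H_{m-1})=pH_m$, which $\delta$ kills. This defines $\gamma_m$. The last assertion holds since $\ker\delta$ is the image of $H_{m+1}$.
\end{proof}

\begin{remark}
\label{rem:witt}
We recall what is needed about the functor $W_m$ of $p$-typical Witt vectors of length $m$. For a ring $A$, truncation $W_{m+1}(A)\to W_m(A)$ is a surjective ring homomorphism, and $v(a)=(0,\dots,0,a)$ is an additive isomorphism from $A$ onto its kernel. The ghost component
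\[
(a_0,\dots,a_m)\longmapsto a_0^{p^m}+pa_1^{p^{m-1}}+\dots+p^ma_m
\]
is a ring homomorphism $W_{m+1}(A)\to A$. Its value modulo $p^{m+1}$ depends only on the $a_i$ modulo $p$, so it induces a natural ring homomorphism
\[
w\colon W_{m+1}(A/pA)\to A/p^{m+1}A\,.
\]

Let $C^\bullet_m$ be the complex of Abelian groups with $C^j_m=\bigoplus_{|I|=j}W_m\big((R/pR)_{f_I}\big)$, whose differential is the usual alternating sum of the maps induced by localization. Thus $C^\bullet_1=\Cdot(\bsf;R/pR)$. We have a commutative diagram with exact rows
\begin{equation}
\label{eqn:ghost}
\minCDarrowwidth14pt
\CD
0@>>>C_1^\bullet@>v>>C^\bullet_{m+1}@>>>C^\bullet_m@>>>0\\
@. @| @VVwV @VV{\overline w}V\\
0@>>>C_1^\bullet@>{p^m}>>\Cdot(\bsf;R/p^{m+1}R)@>>>\Cdot(\bsf;R/p^mR)@>>>0\,.
\endCD
\end{equation}
Modulo $p$, the induced map $\overline w$ sends $(a_0,\dots,a_{m-1})$ to $a_0^{p^m}$.
\end{remark}

The connecting homomorphism of the upper row commutes with Frobenius, as in \cite{Se}. The Bockstein homomorphism need not do so, but we show next that it does under condition~\eqref{eqn:generation}.

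\begin{proposition}
\label{prop:lifting}
Let $\eta_1,\dots,\eta_s$ lie in the image of $H^k_\fraka(R)\to H^k_\fraka(R/pR)$, and suppose that each $\eta\in H^k_\fraka(R/pR)$ satisfies~\eqref{eqn:generation}. Then the map
\[
H^k_\fraka(R/p^mR)\to H^k_\fraka(R/pR)
\]
is surjective for each $m\ge1$.
\end{proposition}

\begin{proof}
We keep the notation of Lemma~\ref{lemma:higher}, and prove by induction on $m$ that both $H_m\to H_1$ and $H^k(C^\bullet_m)\to H_1$ are surjective. This is clear for $m=1$. Assume it for $m$, so that $\gamma_m$ is defined.

Let $\delta_W\colon H^k(C_m^\bullet)\to H^{k+1}_\fraka(R/pR)$ be the connecting homomorphism of the upper row of~\eqref{eqn:ghost}. Suppose $\omega\in H^k(C_m^\bullet)$ has image $\eta\in H_1$. Then $\overline w(\omega)\in H_m$ has image $F^m(\eta)$ in $H_1$, so
\begin{equation}
\label{eqn:compare}
\delta_W(\omega)=\delta\big(\overline w(\omega)\big)=\gamma_m\big(F^m(\eta)\big)\,.
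\end{equation}
By functoriality of Witt vectors, the Frobenius endomorphisms of the rings $(R/pR)_{f_I}$ induce an endomorphism $\Phi$ of the upper row of~\eqref{eqn:ghost}. It raises each Witt coordinate to the $p$-th power. Hence $\Phi(\omega)$ has image $F(\eta)$ in $H_1$, and $\delta_W(\Phi(\omega))=F(\delta_W(\omega))$. Applying~\eqref{eqn:compare} to both sides gives
\[
\gamma_m\big(F^{m+1}(\eta)\big)=F\big(\gamma_m(F^m(\eta))\big)\,.
\]
By the inductive hypothesis, every $\eta\in H_1$ arises from some $\omega$. The additive map
\[
\theta=\gamma_m\circ F-F\circ\gamma_m
\]
therefore vanishes on $F^m(H_1)$. It satisfies $\theta(r\eta)=r^p\theta(\eta)$, and $F^m(H_1)$ generates the $R$-module $H_1$ by~\eqref{eqn:generation}. Thus $\theta=0$.

Consequently $\ker\gamma_m$ is an $F$-stable submodule of $H_1$. It contains each $\eta_i$, since $\eta_i$ lifts to $H_{m+1}$. Using~\eqref{eqn:generation} again, we get $\gamma_m=0$, so $H_{m+1}\to H_1$ is surjective. By~\eqref{eqn:compare} we also get $\delta_W=0$, so $H^k(C^\bullet_{m+1})\to H^k(C^\bullet_m)$ is surjective. This completes the induction.
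\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main Theorem}
\label{sec:main}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{theorem}
\label{thm:main}
Let $R$ be a regular ring, and let $\fraka=(f_1,\dots,f_t)$.
\begin{enumerate}
\item Suppose that a prime integer $p$ is a nonzerodivisor on $R$ and on $H^{k+1}(\bsf;R)$. Then the Bockstein homomorphism
\[
H^k_\fraka(R/p^mR)\to H^{k+1}_\fraka(R/p^mR)
\]
is zero for each $m\ge1$, and the $p$-power torsion submodule of $H^{k+1}_\fraka(R)$ is $p$-divisible.
\item Only finitely many prime integers are zerodivisors on $\bigoplus_kH^k_\fraka(R)$.
\end{enumerate}
More generally, let $R$ be any Noetherian ring. Then \textup{(1)} holds if $\coker\partial^k$ has finite projective dimension at each prime ideal containing $\fraka+pR$, and \textup{(2)} holds if $R_\frakp$ is regular for each prime ideal $\frakp\supseteq\fraka$ of residue characteristic zero.
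\end{theorem}

The proof of (2) uses two known results.

\begin{theorem}[{\cite[Theorem~3.1]{BBLSZ}}]
\label{thm:bblsz}
Let $S$ be a smooth $\ZZ$-algebra, $J$ an ideal of $S$, and $j$ an integer. Then only finitely many prime integers are zerodivisors on $H^j_J(S)$.
\end{theorem}

\begin{theorem}[Popescu \cite{Po}]
\label{thm:popescu}
If $A\to A'$ is a flat homomorphism of Noetherian rings with geometrically regular fibers, then $A'$ is a filtered direct limit of smooth $A$-algebras.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work under the more general hypotheses.

(1) By Lemma~\ref{lemma:generation}, Proposition~\ref{prop:lifting}, and Lemma~\ref{lemma:higher}\,(1), the reduction map
\[
H^k_\fraka(R/p^jR)\to H^k_\fraka(R/p^mR)
\]
is surjective whenever $j\ge m$. The case $j=2m$ says that the Bockstein homomorphism is zero.

The elements of $H^{k+1}_\fraka(R)$ killed by $p^m$ form the image of the connecting homomorphism $\delta_m\colon H^k_\fraka(R/p^mR)\to H^{k+1}_\fraka(R)$. If $\eta'\in H^k_\fraka(R/p^{m+1}R)$ lifts $\eta\in H^k_\fraka(R/p^mR)$, then $\delta_m(\eta)=p\,\delta_{m+1}(\eta')$. The case $j=m+1$ therefore gives the divisibility.

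(2) A finitely generated $R$-module has finitely many associated primes, so almost all prime integers are nonzerodivisors on it. This applies to $H^0_\fraka(R)$, and the modules $H^j_\fraka(R)$ vanish for $j>t$. It remains to treat $H^{k+1}_\fraka(R)$ for a fixed $k\ge0$.

Let $z_1,\dots,z_s$ generate $\ker\partial^k$. Take indeterminates $\bsX=X_1,\dots,X_t$ and tuples of indeterminates $Z_i=(Z_{i,I})_{|I|=k}$ for $1\le i\le s$. Let $B$ be the quotient of $\ZZ[\bsX,Z_1,\dots,Z_s]$ by the equations which state that each $Z_i$ is a cocycle in the Koszul complex on $\bsX$. Sending $\bsX$ to $\bsf$ and $Z_i$ to $z_i$ defines a homomorphism $B\to R$.

Let $\frakp\supseteq\fraka$ be a prime of residue characteristic zero. Then $R_\frakp$ is a regular ring containing $\QQ$, so Theorem~\ref{thm:popescu} applies to $\ZZ\to R_\frakp$. As $B$ is finitely presented over $\ZZ$, the map $B\to R_\frakp$ factors through a smooth $\ZZ$-algebra $S$. As $S$ is finitely presented as well, there exists $g\in R\smallsetminus\frakp$ such that $B\to R_g$ factors as
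\[
B\to S\to R_g\,.
\]
Some syzygy of $\coker\partial^k$ is free at $\frakp$. Replacing $g$ by a multiple outside $\frakp$, we may thus assume that $(\coker\partial^k)_g$ has finite projective dimension over $R_g$.

Let $p$ be a prime integer that is a nonzerodivisor on $R$, on $H^{k+1}(\bsf;R)$, and on $H^{k+1}_{(\bsX)}(S)$. By Theorem~\ref{thm:bblsz}, this excludes only finitely many primes. In the commutative diagram
\[
\CD
H^k_{(\bsX)}(S)@>>>H^k_{(\bsX)}(S/pS)\\
@VVV @VVV\\
H^k_\fraka(R_g)@>>>H^k_\fraka(R_g/pR_g)\,,
\endCD
\]
the upper map is surjective, and the right-hand map commutes with $F$. The latter takes the class of $Z_i$ to the class $\eta_i$ of $z_i$. Hence every $F^e(\eta_i)$ lies in the image of the lower map. By Lemma~\ref{lemma:generation}, applied to $R_g$, these elements generate $H^k_\fraka(R_g/pR_g)$. So the lower map is surjective, i.e., $p$ is a nonzerodivisor on $H^{k+1}_\fraka(R)_g$.

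As $\frakp$ varies, the elements $g$ so obtained generate the unit ideal of $(R/\fraka)\otimes_\ZZ\QQ$. Hence there are finitely many of them, $g_1,\dots,g_r$, such that $\fraka+(g_1,\dots,g_r)$ contains a positive integer $N$. Almost every prime $p$ is coprime to $N$ and is a nonzerodivisor on each $H^{k+1}_\fraka(R)_{g_j}$. For such $p$, an element of $H^{k+1}_\fraka(R)$ killed by $p$ is also killed by a power of each $g_j$ and by a power of $\fraka$. It is then killed by a power of $N$, and so it is zero.
\end{proof}

\begin{corollary}
\label{cor:ass}
Let $\fraka$ be an ideal of a regular ring $R$. There is an integer $N\ge1$ such that, for each $k$, the associated primes of $H^k_\fraka(R[1/N])$ are precisely the contractions of the associated primes of $H^k_\fraka(R\otimes_\ZZ\QQ)$. If $R$ is excellent of finite dimension, then $H^k_\fraka(R[1/N])$ has finitely many associated primes.
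\end{corollary}

\begin{proof}
Let $N$ be the product of the exceptional primes in Theorem~\ref{thm:main}\,(2). Then no associated prime of $H^k_\fraka(R[1/N])$ contains a nonzero integer, which gives the first assertion. The second follows from Murayama's theorem \cite{Mu} that local cohomology modules of an excellent regular $\QQ$-algebra of finite dimension have finitely many associated primes.
\end{proof}

Ma's example \cite{Ma} is a complete regular local ring, so one cannot take $N=1$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Examples}
\label{sec:examples}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Example~\ref{example:ramified} shows that one cannot reduce Theorem~\ref{thm:main} to the unramified case by discarding finitely many primes. Example~\ref{example:hypersurface} shows that the hypotheses for singular rings cannot be omitted.

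\begin{example}
\label{example:ramified}
We construct, by a method of Nagata, a regular domain that is ramified at every prime integer. For each prime $\ell$, set $A_\ell=\ZZ[x_\ell,y_\ell]/(x_\ell y_\ell-\ell)$, and let $A$ be the tensor product of these rings over $\ZZ$. It is a free Abelian group, and $A\otimes\QQ$ is a Laurent polynomial ring, so $A$ is a domain. The ideal $\frakp_\ell=(x_\ell,y_\ell)$ is prime, with $A/\frakp_\ell=\FF_\ell[x_r^{\pm1}\mid r\neq\ell]$. Let $R$ be the localization of $A$ at the complement of $\bigcup_\ell\frakp_\ell$.

An element that does not involve $x_\ell,y_\ell$ lies in $\frakp_\ell$ only if it is divisible by $\ell$. Hence each nonzero element of $A$ lies in finitely many of the $\frakp_\ell$. By prime avoidance, an ideal contained in no $\frakp_\ell$ has elements $a\neq0$ and $b$ that lie in no common $\frakp_\ell$. For $r$ a large prime, $a+x_rb$ then lies in no $\frakp_\ell$. Thus the maximal ideals of $R$ are the ideals $\frakp_\ell R$.

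The ring $A_{\frakp_\ell}$ is obtained from the regular local ring $(A_\ell)_{(x_\ell,y_\ell)}$ by adjoining indeterminates and localizing at the extended maximal ideal, so it is regular. By \cite[Appendix, (E1.1)]{Na}, the ring $R$ is Noetherian. It is therefore regular, and $\ell\in\frakp_\ell^2$ for each $\ell$.
\end{example}

\begin{example}
\label{example:hypersurface}
Take $R=\ZZ[u,v,w,x,y,z]/(ux+vy+wz)$ and $\bsf=x,y,z$. Then $H^3(\bsf;R)=\ZZ[u,v,w]$ is torsion-free, yet $\beta^2_p\neq0$ for every $p$ by \cite[Example~4.2]{SW}. So Theorem~\ref{thm:main}\,(1) fails without the hypothesis on projective dimension. The ring $R\otimes\QQ$ has exactly one singular point, so Theorem~\ref{thm:main}\,(2) fails if the regularity hypothesis is dropped at even one prime ideal.
\end{example}

\begin{remark}
\label{rem:open}
Let $R$ be regular, and let $p$ be as in Theorem~\ref{thm:main}\,(1). Must the divisible $p$-power torsion submodule of $H^{k+1}_\fraka(R)$ be zero? It is zero for smooth $\ZZ$-algebras by \cite{BBLSZ}, and in general it is zero for all but finitely many $p$ by Theorem~\ref{thm:main}\,(2). We have not settled the question for the remaining primes. Excluding divisible torsion is also the main difficulty in the vanishing theorem of Dai and Yang \cite{DY} for ramified regular local rings.
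\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Polynomial rings}
\label{sec:poly}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The finite set of primes excluded in \cite{SW} and \cite{BBLSZ} depends on the coefficients of $\bsf$. For torsion this is unavoidable, as the ideal $\fraka=(p)$ shows. For Bockstein homomorphisms, a single finite set serves for all ideals with a given number of generators of bounded degree.

\begin{theorem}
\label{thm:uniform}
Given $t$ and $d$, there is a constant $C(t,d)$ with the following property. Let $R$ be a polynomial ring over $\ZZ$ in any finite number of variables, and let $\fraka$ be generated by $t$ polynomials of degree at most $d$. Then $\beta^k_p=0$ for each $k$ and each prime $p>C(t,d)$.
\end{theorem}

\begin{proof}
For a prime $p$, let $\KK$ be an algebraic closure of $\FF_p$, and let $\Lambda$ be its ring of Witt vectors, a complete discrete valuation ring with $\Lambda/p\Lambda=\KK$. Call a tuple $\bsf$ in $\KK[\bsx]=\KK[x_1,\dots,x_n]$ \emph{unobstructed} if the maps
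\[
H^k_{(\bsf)}\big((\Lambda/p^2\Lambda)[\bsx]\big)\to H^k_{(\bsf)}\big(\KK[\bsx]\big)
\]
are surjective for all $k$. On the left one uses any lift of $\bsf$; the choice does not matter, since $p$ is nilpotent. By faithfully flat base change, it suffices to prove that for $p>C(t,d)$ every $t$-tuple of degree at most $d$ is unobstructed.

We first fix $n$. Let $P$ be the polynomial ring over $\ZZ$ on the coefficients of the generic $t$-tuple of degree at most $d$, so that tuples over $\KK$ correspond to homomorphisms $P\to\KK$. Suppose obstructed tuples exist for infinitely many $p$. Choose an ideal $J\subseteq P$ maximal with the property that obstructed homomorphisms $P/J\to\KK$ exist for infinitely many $p$. Each such homomorphism kills one of the finitely many minimal primes of $J$, so $J$ is prime. Also $J\cap\ZZ=0$.

By generic smoothness and generic freeness, there is an element $b\in P\smallsetminus J$ such that $Q=(P/J)_b$ is smooth over $\ZZ$, and the Koszul cohomology modules of the generic tuple over $Q[\bsx]$ are free over $Q$. Their formation then commutes with base change on $Q$. By smoothness, each homomorphism $Q\to\KK$ lifts to $Q\to\Lambda$. The corresponding tuple thus has a lift to $\Lambda[\bsx]$ whose Koszul cohomology is free over $\Lambda$, and it is unobstructed by Theorem~\ref{thm:main}\,(1). So every obstructed homomorphism $P/J\to\KK$ kills $b$, contradicting the maximality of $J$. This gives a bound $C(n,t,d)$ for each $n$.

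To remove the dependence on $n$, we use the theorem of Ananyan and Hochster \cite{AH} on small subalgebras, applied to the homogeneous components of the $f_i$. It provides an integer $s_0$, depending only on $t$ and $d$ and not on the algebraically closed field $\KK$, such that $f_1,\dots,f_t\in\KK[g_1,\dots,g_s]$ for some regular sequence of forms $g_1,\dots,g_s$ with $s\le s_0$. Write $f_i=h_i(g_1,\dots,g_s)$, where $h_i\in\KK[\bsy]=\KK[y_1,\dots,y_s]$ has degree at most $d$.

The homomorphism $\KK[\bsy]\to\KK[\bsx]$ sending $y_j$ to $g_j$ is flat, so $H^k_{(\bsf)}(\KK[\bsx])$ is generated by the image of $H^k_{(\bsh)}(\KK[\bsy])$. This homomorphism lifts to $\Lambda[\bsy]\to\Lambda[\bsx]$. Hence $\bsf$ is unobstructed whenever $\bsh$ is, and we may take $C(t,d)=\max_{s\le s_0}C(s,t,d)$.
\end{proof}

\begin{example}
The constant must depend on $t$, even when $d=2$. Given $p$, take the barycentric subdivision of a triangulation of the $p$-fold dunce cap. Its Stanley--Reisner ideal is generated by quadratic monomials, and some $\beta^k_p$ is nonzero by \cite[Example~5.11]{SW}.
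\end{example}

Taking the coefficients into account, one can bound the torsion primes explicitly. We use the following result of \`Alvarez Montaner, Blickle, and Lyubeznik \cite[Corollary~4.4]{ABL}, in the manner of \cite{BBLSZ}. Let $A=\FF_p[x_1,\dots,x_n]$, and let $U$ be a finitely generated submodule of $H^k_\fraka(A)$ with
\[
U\subseteq AF(U)\qquad\text{and}\qquad\bigcup_eAF^e(U)=H^k_\fraka(A)\,,
\]
i.e., a \emph{root} in the sense of \cite{Ly2}. Then $U$ generates $H^k_\fraka(A)$ over the ring of differential operators of $A$.

\begin{theorem}
\label{thm:effective}
Let $R=\ZZ[x_1,\dots,x_n]$, and let $\fraka\neq0$ be generated by polynomials $f_1,\dots,f_t$ of degree at most $d$. Let $h$ be the sum of the absolute values of all their coefficients. Then, for $k\ge0$, the product of the prime integers that are zerodivisors on $H^{k+1}_\fraka(R)$ is at most
\[
h^{\binom tk\binom{n+kd}{n}}\,.
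\]
\end{theorem}

\begin{proof}
Let $L^j\subseteq K^j(\bsf;R)$ consist of the tuples whose entries have degree at most $jd$. Then $\partial^k$ maps $L^k$ to $L^{k+1}$, and $L^k$ is a free Abelian group of rank $\binom tk\binom{n+kd}n$. In the monomial bases, the absolute values of the entries in each column of this map add up to at most $h$. Let $\Delta$ be a nonzero minor of the largest possible size, with $\Delta=1$ if the map is zero. Then $|\Delta|$ satisfies the displayed bound. It suffices to show that each prime $p$ not dividing $\Delta$ is a nonzerodivisor on $H^{k+1}_\fraka(R)$.

For such $p$ the rank of $L^k\to L^{k+1}$ does not drop modulo $p$, so each cocycle in $L^k/pL^k$ lifts to a cocycle in $L^k$. Set $A=R/pR$, and let $U\subseteq H^k_\fraka(A)$ be the submodule generated by the classes of these cocycles. Then $U$ lies in the image of $H^k_\fraka(R)$.

We claim that $U$ is a root. Represent a class $\eta$ by a cocycle $a\in K^k(\bsf^q;A)$, where $q=p^e$, and choose $c\ge0$ such that the entries of $a$ have degree at most $qkd+c$. Passing from $q$ to $q'>q$ multiplies $a_I$ by $f_I^{q'-q}$, so the same $c$ serves for $q'$. Assume then that $q>c$, and write
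\[
a=\sum_{0\le\alpha_1,\dots,\alpha_n<q}\bsx^\alpha\,b_\alpha^{[q]}\qquad\text{with } b_\alpha\in K^k(\bsf;A)\,.
\]
Since $c<q$, each $b_\alpha$ lies in $L^k/pL^k$. The cocycle condition on $a$ reads $\sum_\alpha\bsx^\alpha(\partial^kb_\alpha)^{[q]}=0$. As the $\bsx^\alpha$ form a basis of $A$ over its subring of $q$-th powers, each $b_\alpha$ is a cocycle. Thus $\eta\in AF^e(U)$. For the generators of $U$ one may take $c=0$ and $q=p$, so $U\subseteq AF(U)$. This proves the claim.

The differential operators of $A$ are generated by $A$ and the divided powers of the partial derivatives. These lift to $R$ and act on $\Cdot(\bsf;R)$, so the image of $H^k_\fraka(R)\to H^k_\fraka(A)$ is stable under them. As this image contains the root $U$, it equals $H^k_\fraka(A)$. Hence $p$ is a nonzerodivisor on $H^{k+1}_\fraka(R)$.
\end{proof}

\begin{example}
Fix $n\ge1$, let $m\ge2$, and choose a prime $p$ between $2^{m^n-1}$ and $2^{m^n}$. The binary expansion of $p$ gives a polynomial $g$ with coefficients $0$ and $1$, of degree less than $m$ in each variable, such that $g(2,2^m,\dots,2^{m^{n-1}})=p$. Then
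\[
\fraka=\big(x_1-2,\ x_2-x_1^m,\ \dots,\ x_n-x_{n-1}^m,\ g\big)
\]
is a maximal ideal containing $p$, so $p$ is a zerodivisor on $H^{n+1}_\fraka(R)$. Here one may take $d=nm$, and $h\le m^n+2n+1$. As $m$ grows, $\log p$ has order $m^n$, while the logarithm of the bound in Theorem~\ref{thm:effective} is $O(m^n\log m)$. Thus the order of growth of the exponent in that bound is correct up to a logarithmic factor.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
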